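\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Spec}{Spec}

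\title[Sums of iterated powers]{Sums of iterated powers \\ are defined in bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the complex polynomials computed by a fixed arithmetic circuit whose inputs are polynomials of bounded degree and whose gates may also raise to powers and rescale. We prove that their Zariski closure is cut out, as a set, by equations whose degree depends neither on the exponents nor on the number of variables. This covers the secant varieties of the variety of $m$th powers of forms of any given degree, and the varieties of deep polynomial neural networks. Secant varieties of Veronese embeddings, treated by Sam, are the case of linear inputs and one layer of powers. We also show that every polynomial in the closure is computed exactly by a circuit of bounded size. The proofs treat the exponents as constants of a differential field, and rest on an extension theorem for differential specializations in that field.
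\end{abstract}

\maketitle

\section{Introduction}

A {\bf circuit} $\Gamma$ consists of integers $e_1, \dots, e_r \ge 0$ and nonzero polynomials
\[
p_j \in \bC[g_1, \dots, g_r, y_1, \dots, y_{j-1}], \qquad j = 1, \dots, s+1.
\]
Let $\bfm = (m_1, \dots, m_s) \in \bN^s$. To run $\Gamma$ with exponents $\bfm$, choose polynomials $g_i \in \bC[x_1, \dots, x_n]$ of degree $\le e_i$ and scalars $c_1, \dots, c_s$, and compute in turn
\[
y_j = c_j \, p_j(g, y_1, \dots, y_{j-1})^{m_j} \quad (j = 1, \dots, s), \qquad f = p_{s+1}(g, y_1, \dots, y_s).
\]
Inputs with $e_i = 0$ play the role of adjustable weights. Let $X_{\bfm,n}(\Gamma)$ be the Zariski closure of the set of outputs $f$. By an equation for it we mean a polynomial in the coefficients of $f$.

The simplest interesting circuit adds up $r$ powers of linear forms, and it produces the $r$th secant variety of a Veronese embedding. Sam \cite{sam} proved that the ideal of this variety is generated in a degree that depends only on $r$. His proof uses a special feature of linear forms: differentiating $\ell^d$ gives a multiple of $\ell^{d-1}$, so the varieties for different exponents map to one another. Such maps are already missing for powers of quadrics. Our main result is that, for set-theoretic equations, the uniformity holds for every circuit.

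\begin{theorem} \label{thm:main}
For every circuit $\Gamma$ there is a constant $C(\Gamma)$ such that, for all $\bfm$ and all $n$, the variety $X_{\bfm,n}(\Gamma)$ is the zero set of equations of degree $\le C(\Gamma)$.
\end{theorem}

We single out two cases. The first belongs to the Waring problem for powers of forms of higher degree, studied by Fr\"oberg, Ottaviani and Shapiro \cite{FOS}.

\begin{theorem} \label{thm:powers}
The Zariski closure of the set of sums $g_1^m + \cdots + g_r^m$, where the $g_i$ are forms of degree $e$ in $n$ variables, is the zero set of equations whose degree is bounded in terms of $r$ and $e$ alone.
\end{theorem}

In the second case the powers are nested. A polynomial neural network computes
\[
x \mapsto W_{L+1} \, \sigma_{m_L}(W_L \cdots \sigma_{m_2}(W_2 \, \sigma_{m_1}(W_1 x)) \cdots),
\]
where $W_i$ is a $d_i \times d_{i-1}$ matrix and $\sigma_m$ raises each coordinate to the $m$th power. The Zariski closure of the set of these maps is the {\bf neurovariety} of the architecture \cite{KTB, KLW}.

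\begin{theorem} \label{thm:networks}
A neurovariety is the zero set of equations whose degree is bounded in terms of the widths $d_1, \dots, d_{L+1}$, independently of the activation degrees $m_1, \dots, m_L$ and of the input dimension $d_0$.
\end{theorem}

The idea is to replace the relation $y = cp^m$, which has degree $m$, by the differential relation $p \, dy = m \, y \, dp$, in which $m$ is only a coefficient. The outputs of $\Gamma$ then satisfy differential equations whose size does not depend on $\bfm$. These give equations of bounded degree for $X_{\bfm,n}(\Gamma)$, and the difficulty is to show that they have no other polynomial solutions. This is a question about singular solutions, of the kind that appears in the Ritt problem \cite{ritt}. The usual tool for such a question would be the extension of a specialization to a valuation ring, and this fails for general differential fields. We show that it holds, in a strong form, for the fields that come from circuits. Consequently every polynomial solution lies at a regular point of one of finitely many polynomial vector fields, where it can be approached by moving the initial condition.

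Our results are set-theoretic, so they do not contain the ideal-theoretic statement of \cite{sam}. We do not know whether the prime ideals of the $X_{\bfm,n}(\Gamma)$ are generated in bounded degree, and the proof gives no explicit value of $C(\Gamma)$.

\subsection{Complements}

The set of outputs of a circuit is rarely closed. The proof also describes the points that are added in the closure.

\begin{theorem} \label{thm:exact}
There is a constant $C'(\Gamma)$ such that, for all $\bfm$ and $n$, every element of $X_{\bfm,n}(\Gamma)$ can be computed exactly from polynomials of degree $\le \max_i e_i$ by at most $C'(\Gamma)$ additions and multiplications, together with $s$ operations of raising to a power.
\end{theorem}

Theorem~\ref{thm:pde} is a sharper form of Theorem~\ref{thm:main}: the equations can be taken to be partial differential equations of bounded order and degree, imposed on restrictions to a bounded number of variables. Circuits with several outputs are treated in \S\ref{sec:outputs}.

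\begin{remark}
The free scalars $c_j$ are necessary. For $m \ge 3$, the polynomials $g + g^m$ with $g = ax + b$ form a closed set. It meets the line $\{x^m + tx \mid t \in \bC\}$ in the $m$ points where $t^m = 1$, so it needs an equation of degree at least $m$.
\end{remark}

\subsection{Outline of argument}

By noetherian induction, it is enough to treat the exponents in a dense open subset of a given irreducible variety $T \subseteq \bC^s$. There are four steps.

\begin{enumerate}[\rm 1.]
\item We study differential fields built by solving first order linear equations. In such a field, every differential specialization extends to a valuation ring that contains all logarithmic derivatives, and these rings are unions of finitely generated differential algebras. This is \S\ref{sec:towers}.

\item The Taylor coefficients of the general output of $\Gamma$ lie in a field of this kind, with constants containing $\bC(T)$. Applying step 1 in one variable gives finitely many polynomial vector fields, which we call charts. They determine an order $\ell$ beyond which Taylor coefficients carry no new information. This is \S\ref{sec:circuits}.

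\item We form the set of $\ell$-jets that are limits of outputs along arcs which stay in a chart. Finiteness theorems for $\GL$-varieties show that membership in this set is decided in a bounded number of variables. This is \S\ref{sec:limits}.

\item In that number of variables, step 1 and a compactness argument give finitely many differential equations which force the general jet of a polynomial into this set. The corresponding arc then converges to the polynomial itself. This is \S\ref{sec:proof}.
\end{enumerate}

\subsection{Relation to previous work}

\begin{itemize}
\item For $e = 1$, Theorem~\ref{thm:powers} follows from \cite{sam}; see \cite{sam2} for syzygies and \cite{DK} for Segre products. For $r = 1$ and binary forms, a covariant of Hilbert gives equations of degree $e+1$ for all $m$; see \cite{AC}. We know of no earlier bound independent of the exponents for general $r$ and $e$, or for general deep networks.

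\item For one fixed $\bfm$, a bound independent of $n$ is a case of Draisma's theorem \cite{draisma}. We use that theorem, and its refinements by Bik, Draisma, Eggermont and Snowden \cite{BDES1, BDES2}, in step 3. These results concern tensors of a fixed degree, and our task is to reduce to that situation.

\item Maximal differential specializations were studied by Blum \cite{blum} and Morrison \cite{morrison}. Our use of linear equations to extend them is in the spirit of Kolchin \cite{kolchin}. The term ``monotone'' is taken from \cite{ADH}.

\item Removing one term at a time by dividing and differentiating, as in Lemma~\ref{lem:lattice}, is the basic step in the theory of fewnomials \cite{khovanskii}. Dutta, Dwivedi and Saxena \cite{DDS} use it to compute limits of depth three circuits exactly. For sums of powers of linear forms, a much more precise version of Theorem~\ref{thm:exact} is known \cite{DGIJL}.
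\end{itemize}

\subsection{Conventions}

A differential ring is a commutative $\mathbf{Q}$-algebra with commuting derivations $\partial_1, \dots, \partial_n$. A subring or ideal is differential if it is stable under them. We use the standard fact that a proper differential ideal is contained in a prime differential ideal \cite[Chapter I]{kaplansky}. ``Finitely generated'' always refers to the ordinary algebra or module structure, without use of the derivations. The logarithmic derivatives of a differential field $L$ are the elements $\partial_i u / u$ with $u \in L^\times$.

For a power series $f$, we write $f^{\le \ell}$ for the sum of its terms of degree $\le \ell$. A vector over $\bC(\!(\eps)\!)$ {\bf converges} if its coordinates lie in $\bC[\![\eps]\!]$, and its limit is its value at $\eps = 0$.

\section{Differential algebra of towers} \label{sec:towers}

Let $K$ be a field of characteristic $0$ on which the derivations vanish.

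\begin{definition}
A differential field $L$ is a {\bf tower} over $K$ if there is a chain of differential subfields $K = E_0 \subset \cdots \subset E_k = L$ such that $E_{j+1} = E_j(y)$, where $y$ is transcendental over $E_j$ and
\[
\partial_i y = \alpha_i y + \beta_i \qquad (i = 1, \dots, n).
\]
Here $\beta_i \in E_j$, and $\alpha_i$ is a $K$-multiple of a logarithmic derivative of $E_j$.

A valuation ring of $L$ is {\bf monotone} if it contains $K$ and all logarithmic derivatives of $L$. We allow $L$ itself as a valuation ring.
\end{definition}

If $\cO$ is monotone, then $\cO u$ is stable under the derivations for every $u \in L$.

\begin{lemma} \label{lem:lattice}
Let $E \subset E(y)$ be a step in a tower. Let $\cO_0 \subseteq E$ be a differential subring containing $K$ and all logarithmic derivatives of $E$. For every $P \in E[y]$, the $\cO_0$-module
\[
\Lambda(P) = \sum_{\nu \in \bN^n} \cO_0 \, \partial^\nu P
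\]
is finitely generated.
\end{lemma}

\begin{proof}
Suppose that $P \ne 0$ has leading term $b y^t$, and fix $i$. The element $\gamma = \partial_i b / b + t \alpha_i$ lies in $\cO_0$, and $(\partial_i - \gamma) P$ has degree $< t$ in $y$. Repeating this, we find a product of $t+1$ operators of the form $\partial_i - \gamma$, with $\gamma \in \cO_0$, that kills $P$. Since $\cO_0$ is differential, expanding the product gives
\[
\partial_i^{t+1} P \in \sum_{k \le t} \cO_0 \, \partial_i^k P.
\]
Differentiating this relation shows that if $\nu_i > t$, then $\partial^\nu P$ is an $\cO_0$-linear combination of derivatives of $P$ of smaller total order. Hence the $\partial^\nu P$ with all $\nu_i \le t$ generate $\Lambda(P)$.
\end{proof}

\subsection{Extending specializations}

\begin{theorem} \label{thm:extension}
Let $L$ be a tower over $K$, let $R \subseteq L$ be a differential $K$-subalgebra, and let $\fp$ be a prime differential ideal of $R$. There is a monotone valuation ring of $L$ which contains $R$ and whose maximal ideal contracts to $\fp$.
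\end{theorem}

\begin{proof}
Consider the pairs $(\cO, \fm)$ where $R \subseteq \cO \subseteq L$ is a differential subring and $\fm$ is a prime differential ideal with $\fm \cap R = \fp$. Write $(\cO, \fm) \le (\cO', \fm')$ if $\cO \subseteq \cO'$ and $\fm' \cap \cO = \fm$. Zorn's lemma gives a maximal pair $(\cO, \fm)$. Localizing at $\fm$ gives another pair, so $\cO$ is local with maximal ideal $\fm$. We first prove:
\begin{equation} \label{eqn:principal}
\parbox{0.8\textwidth}{every finitely generated $\cO$-submodule of $L$ that is stable under the derivations is generated by one element.}
\end{equation}
Let $u_1, \dots, u_t$ be nonzero generators. Choose an ordinary valuation ring $V$ of $L$ that dominates $\cO$, and number the generators so that $u_1$ has the smallest value. Then $\cO' = \cO[u_2/u_1, \dots, u_t/u_1]$ lies in $V$. It is a differential ring, because
\[
\partial_i \Big( \frac{u_k}{u_1} \Big) = \frac{\partial_i u_k}{u_1} - \frac{u_k}{u_1} \cdot \frac{\partial_i u_1}{u_1}.
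\]
The differential ideal $\fm \cO'$ lies in the maximal ideal of $V$, so it is proper and is contained in a prime differential ideal. That prime contracts to $\fm$, since $\fm$ is maximal. Therefore $\cO' = \cO$, which proves \eqref{eqn:principal}.

Next we show by induction on $j$ that $\cO$ contains all logarithmic derivatives of $E_j$. This is clear for $j = 0$. Assume it for $j$, write $E_{j+1} = E_j(y)$, and let $P \in E_j[y]$ be nonzero. Lemma~\ref{lem:lattice}, applied with $\cO_0 = \cO \cap E_j$, shows that $\cO \Lambda(P)$ is finitely generated. By \eqref{eqn:principal} it equals $\cO u$ for some $u \ne 0$. As $\partial_i u \in \cO u$ and $\fm$ is differential, $\fm u$ is stable under the derivations. So if $P$ were in $\fm u$, all of its derivatives would be too, giving $\cO u \subseteq \fm u$. This is false, so $\cO P = \cO u$ and $\partial_i P / P \in \cO$. Every element of $E_{j+1}^\times$ is a ratio of two such $P$, which completes the induction.

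Finally, for $u \in L^\times$ the module $\cO + \cO u$ is now known to be stable, so it is principal. Since $\cO$ is local, it is generated by $1$ or by $u$. Thus $\cO$ is a valuation ring.
\end{proof}

\subsection{Finite generation}

\begin{theorem} \label{thm:fg}
Let $\cO$ be a monotone valuation ring of a tower $L$. Every finite subset of $\cO$ is contained in a finitely generated differential $K$-subalgebra of $\cO$.
\end{theorem}

\begin{proof}
Two such subalgebras generate a third, so it suffices to treat one nonzero element. We use induction on the length of the tower. Write $L = E(y)$ and $\cO_0 = \cO \cap E$, which is a monotone valuation ring of $E$. Write the element as $P/Q$ with $P, Q \in E[y]$.

By Lemma~\ref{lem:lattice}, the $\cO_0$-module $\Lambda(P) + \Lambda(Q)$ has a finite generating set $w_1 = Q$, $w_2 = P$, $w_3, \dots, w_t$. It is stable under the derivations, so $\partial_i w_k = \sum_l \gamma_{ikl} w_l$ with $\gamma_{ikl} \in \cO_0$. By induction, the $\gamma_{ikl}$ lie in a finitely generated differential $K$-subalgebra $R_0 \subseteq \cO_0$. The quotient rule shows that
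\[
R_0[w_2/Q, \dots, w_t/Q]
\]
is a differential ring, and it contains $P/Q$. It lies in $\cO$ because $\cO Q$ contains $P$ and $Q$ and is stable under the derivations, so that $w_k \in \cO Q$ for all $k$.
\end{proof}

\begin{corollary} \label{cor:charts}
Let $S$ be a finite subset of a tower $L$. There are finitely many finitely generated differential $K$-subalgebras of $L$, each containing $S$, such that every monotone valuation ring containing $S$ contains one of them.
\end{corollary}

\begin{proof}
Identify subsets of $L$ with points of the compact space $\{0,1\}^L$. The monotone valuation rings that contain $S$ form a closed subset, since each of the conditions defining them involves finitely many elements of $L$. On this subset, containing a given finitely generated $K$-algebra is an open condition. By Theorem~\ref{thm:fg}, the open sets attached to the finitely generated differential $K$-subalgebras containing $S$ form a cover. Take a finite subcover.
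\end{proof}

\section{Circuits and differential equations} \label{sec:circuits}

Fix a circuit $\Gamma$ and an irreducible affine locally closed subvariety $T \subseteq \bC^s$. Let $\mu_1, \dots, \mu_s$ be the coordinate functions on $T$, and set $K = \bC(T)$. We will replace $T$ by a dense affine open subset a finite number of times.

\subsection{The field of a circuit} \label{ss:field}

Let $\cP_n$ be the vector space of tuples $\xi = (g_1, \dots, g_r, y_1, \dots, y_s)$, where $g_i$ is a polynomial of degree $\le e_i$ in $n$ variables and $y_j$ is a scalar. The scalar $y_j$ is meant to be the value of the $j$th gate at the origin. As coordinates on $\cP_n$ we use the $y_j$ and the $g_{i,\nu} = (\partial^\nu g_i)(0)$ for $|\nu| \le e_i$. We regard $p_j$ as a function on $\cP_n$ by substituting $g_{i,0}$ for $g_i$, and set
\[
\pi = p_1 \cdots p_s, \qquad F = p_{s+1}, \qquad A_n = \bC[T \times \cP_n][1/\pi].
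\]
Let $L_n$ be the fraction field of $A_n$. Define $\bC[T]$-linear derivations of $A_n$, recursively in $j$, by
\[
\partial_k g_{i,\nu} = g_{i,\nu + 1_k}, \qquad \partial_k y_j = \mu_j \, y_j \, \frac{\partial_k p_j}{p_j},
\]
where $1_k$ is the $k$th unit vector and $g_{i,\nu} = 0$ if $|\nu| > e_i$. These derivations commute, as one checks on the generators by induction on $j$. Adjoining to $K$ the $g_{i,\nu}$ in order of decreasing $|\nu|$, and then $y_1, \dots, y_s$, shows that $L_n$ is a tower over $K$. The derivation $\pi \partial_k$ preserves $\bC[T \times \cP_n]$, so $\pi^{2|\nu|} \partial^\nu F$ is a polynomial.

Let $\bfm \in T$, and let $\xi$ be a point of $\cP_n$ over a field $\Omega \supseteq \bC$ with $\pi(\xi) \ne 0$. Taylor expansion
\[
\tau \colon A_n \to \Omega[\![x_1, \dots, x_n]\!], \qquad u \mapsto \sum_\nu (\partial^\nu u)(\bfm, \xi) \, \frac{x^\nu}{\nu!}
\]
is a homomorphism of differential rings. Put
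\[
F_{\bfm,\xi} = \tau(F), \qquad h_j = \tau(p_j) / p_j(\xi) \quad (j = 1, \dots, s).
\]

\begin{lemma} \label{lem:taylor}
Suppose that $\bfm \in T \cap \bN^s$. Then $\tau(y_j) = y_j(\xi) \, h_j^{m_j}$, the $h_j$ are polynomials, and $F_{\bfm,\xi}$ is an output of $\Gamma$ over $\Omega$. The $F_{\bfm,\xi}$ with $\Omega = \bC$ are dense in $X_{\bfm,n}(\Gamma)$.
\end{lemma}

\begin{proof}
We have $\tau(g_{i,0}) = g_i$. All partial derivatives of $\tau(y_j) h_j^{-m_j}$ vanish, and its constant term is $y_j(\xi)$. So $\tau(y_1), \dots, \tau(y_s), \tau(F)$ are the polynomials that $\Gamma$ computes from the inputs $g_i$ and the scalars $c_j = y_j(\xi) / p_j(\xi)^{m_j}$. Since $p_j$ does not involve $y_j, \dots, y_s$, the map $\xi \mapsto (g, c)$ is birational. This gives the last statement.
\end{proof}

For $v \in \bC^n$, restricting the inputs to the line $t \mapsto tv$ defines a linear map $\rho_v \colon \cP_n \to \cP_1$. Pullback along $\rho_v$ fixes $F$ and the $p_j$, and carries the derivation $\partial$ of $A_1$ to $\partial_v = \sum_k v_k \partial_k$. Hence $F_{\bfm, \rho_v \xi}(t) = F_{\bfm,\xi}(tv)$, and likewise for the $h_j$. If $v \ne 0$, then $\rho_v$ is surjective and induces an embedding $\rho_v^* \colon L_1 \to L_n$. The inverse image of a monotone valuation ring under $\rho_v^*$ is monotone.

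\subsection{Charts} \label{ss:charts}

Apply Corollary~\ref{cor:charts} to the one-variable field $L_1$ and the set
\[
S = \{F, \ \partial p_1 / p_1, \ \dots, \ \partial p_s / p_s\}.
\]
For each of the resulting algebras, choose generators $u = (u_1, \dots, u_q)$ which include $S$ and have $u_1 = F$. We call these finitely many tuples the {\bf charts}. For each chart we can write
\begin{equation} \label{eqn:chart}
u_k = a_k / a_0, \qquad \partial u_k = H_k(u_1, \dots, u_q),
\end{equation}
where $a_0, \dots, a_q \in \bC[T \times \cP_1]$ and the $H_k$ are polynomials over $K$. Shrink $T$ so that the $H_k$ have coefficients in $\bC[T]$. Then \eqref{eqn:chart} holds in the differential ring $A_1[1/a_0]$, so it and all of its derivatives can be evaluated at any point where $\pi a_0 \ne 0$.

Since $L_1$ has finite transcendence degree over $K$, there is also a nonzero polynomial $P_0 \in \bC[T][z_0, \dots, z_k]$, for some $k$, with
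\begin{equation} \label{eqn:ode}
P_0(F, \partial F, \dots, \partial^k F) = 0.
\end{equation}
Shrink $T$ so that its specialization $P_{0,\bfm}$ is nonzero for all $\bfm \in T$.

\subsection{An identity theorem}

The next lemma is well known; see \cite{gabrielov} for explicit bounds.

\begin{lemma} \label{lem:mult}
For all $q$ and $\delta$ there is an $\ell$ with the following property. If $w \in \bC[\![t]\!]^q$ solves a system $w' = H(w)$, where $H$ is polynomial of degree $\le \delta$, and $w_1 \equiv w_2 \pmod{t^{\ell+1}}$, then $w_1 = w_2$.
\end{lemma}

\begin{proof}
Let $\theta$ be the vector field of degree $\delta$ whose coefficients are indeterminates. In the polynomial ring in these indeterminates and the $w_i$, the elements $\theta^j(w_1 - w_2)$ generate an ideal that is already generated by those with $j \le \ell$, for some $\ell$. Evaluating $\theta^j(w_1 - w_2)$ at $(H, w(0))$ gives the $j$th derivative of $w_1 - w_2$ at $0$.
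\end{proof}

\begin{proposition} \label{prop:identity}
There is an $\ell$ with the following property. Let $\bfm \in T$, and let $f \in \bC[x_1, \dots, x_n]$ be such that $f(x + tv)$ satisfies the differential equation $P_{0,\bfm} = 0$ in $t$ for all $x, v \in \bC^n$. Then there is a nonzero polynomial $\Delta(x,v)$ such that, whenever $\Delta(x,v) \ne 0$ and $w \in \bC[\![t]\!]^q$ solves the system $w' = H_\bfm(w)$ of a chart,
\[
w_1(t) \equiv f(x + tv) \pmod{t^{\ell+1}} \quad \text{implies} \quad w_1(t) = f(x + tv).
\]
\end{proposition}

\begin{proof}
Consider the nonzero $Q \in \bC[z_0, \dots, z_k]$ of degree $\le \deg P_0$ that vanish in $\bC[x,v]$ after substituting $\partial_v^i f$ for $z_i$. One of them is $P_{0,\bfm}$. Choose one for which the largest index $l$ of a variable that occurs is minimal, and then one of minimal degree. Write $Q_i = \partial Q / \partial z_i$. By minimality, the same substitution turns $Q_l$ into a nonzero polynomial $\Delta(x,v)$.

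Suppose that $\Delta(x,v) \ne 0$. Let $z_i(t)$ be the $i$th derivative of $f(x+tv)$, and let $\zeta = 1/Q_l(z) \in \bC[\![t]\!]$. Then
\[
z_i' = z_{i+1} \ \ (i < l), \qquad z_l' = -\zeta \sum_{i < l} Q_i(z) z_{i+1}, \qquad \zeta' = -\zeta^2 \sum_{i \le l} \frac{\partial Q_l}{\partial z_i}(z) \, z_i'.
\]
This is a polynomial system for $(z_0, \dots, z_l, \zeta)$ whose dimension and degree are bounded in terms of $P_0$. Take its product with the system of the chart and apply Lemma~\ref{lem:mult}. There are finitely many charts, so one $\ell$ works in all cases.
\end{proof}

We fix this $\ell$ from now on.

\section{Limits in all dimensions} \label{sec:limits}

\subsection{$\GL$-varieties}

Let $\Omega$ be an uncountable algebraically closed field of characteristic $0$. Fix a finite list of degrees, possibly including $0$. Let $U_n$ be the space of tuples of forms of these degrees in $n$ variables over $\Omega$, and let $U_\infty = \varprojlim U_n$. We view $U_n$ as a subspace of $U_\infty$; setting the remaining variables to zero is a retraction. The group $\GL = \bigcup_n \GL_n(\Omega)$ acts on $U_\infty$. Let $W$ be a second system of the same kind. A {\bf natural map} $U \to W$ is a family of polynomial maps $U_n \to W_n$ that commute with all linear substitutions of variables. We also allow a factor $B$, an affine variety with trivial action. A subset of $B \times U_\infty$ is {\bf $\GL$-constructible} if it is a Boolean combination of closed $\GL$-stable subsets.

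We use the following three results.

\begin{theorem} \label{thm:gl}
\begin{enumerate}[\rm (a)]
\item \cite{draisma} Closed $\GL$-stable subsets of $B \times U_\infty$ satisfy the descending chain condition. Each of them is the zero set of the $\GL$-translates of finitely many polynomials.
\item \cite{BDES1} The image of a $\GL$-constructible set under a natural map is $\GL$-constructible.
\item \cite{BDES2} Let $\phi \colon U \to W$ be a natural map. Every point in the closure of $\phi(U_\infty)$ is the limit of $\phi(u(\eps))$ for some series $u(\eps) = \sum_{i \ge -N} u_i \eps^i$ with $N \in \bN$ and $u_i \in U_\infty$.
\end{enumerate}
\end{theorem}

Call a point as in (c) an {\bf $N$-limit} of $\phi$. If $\phi$ has degree $\le \delta$, then the terms with $i > \delta N$ affect neither the convergence nor the limit, and we always omit them. Convergence is a closed $\GL$-stable condition on $(u_{-N}, \dots, u_{\delta N})$, and the limit is a natural function of this tuple. By (b), the $N$-limits form a $\GL$-constructible set. The same holds in $B \times W_\infty$ for a family of natural maps parametrized by $B$. An $N$-limit that lies in $W_n$ can be realized with $u_i \in U_n$, by applying the retraction.

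The next lemma is the uniformity of limits established in \cite{BDES2}. We include its deduction from Theorem~\ref{thm:gl}.

\begin{lemma} \label{lem:uniform}
For a natural map $\phi \colon U \to W$, there is a single $N$ such that every point in the closure of $\phi(U_\infty)$ is an $N$-limit.
\end{lemma}

\begin{proof}
Let $Y_N$ be the set of points in the closure that are not $N$-limits. The $Y_N$ are $\GL$-constructible and decreasing, so by (a) their closures are eventually equal to one set $Y$. Suppose that $Y \ne \emptyset$. By (a) and the connectedness of the groups $\GL_n$, it has finitely many irreducible components; let $Y'$ be one. Each $Y_N$ contains a nonempty open subset of $Y'$. The coordinate ring of $Y'$ is a countably generated domain and $\Omega$ is uncountable, so these open sets have a common point. This contradicts (c).
\end{proof}

\begin{lemma} \label{lem:restrict}
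Let $Z \subseteq B \times W_\infty$ be $\GL$-constructible. There is an $n_0 \ge 1$ such that, for every $n$ and every $(b, w) \in B \times W_n$, we have $(b,w) \in Z$ if and only if $(b, w \circ M) \in Z$ for a general linear map $M \colon \Omega^{n_0} \to \Omega^n$.
\end{lemma}

\begin{proof}
Write $Z$ as a Boolean combination of closed stable sets. By (a), each of them is defined by the translates of finitely many equations, which involve only the first $n_0$ variables for some $n_0$. Let $Y$ be one of these sets. Every matrix is a corner of an invertible matrix, so $(b,w) \in Y$ if and only if the equations of $Y$ vanish at $(b, w \circ M)$ for all $M$. In that case $(b, w \circ M) \in Y$ for all $M$. Otherwise $(b, w \circ M) \notin Y$ for general $M$.
\end{proof}

\subsection{Limits inside a chart} \label{ss:good}

Let $\cJ_n$ be the space of polynomials of degree $\le \ell$ in $n$ variables. For each chart and each $\bfm \in T$, define a map on $\cP_n \times \bC^2$ by
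\begin{equation} \label{eqn:phi}
\phi_\bfm(\xi, \lambda, \lambda') = \Big( \lambda' \pi(\xi)^{2\ell}, \ \ \lambda' \pi(\xi)^{2\ell} F_{\bfm,\xi}^{\le \ell}, \ \ \big( \lambda \, a_k(\bfm, \rho_v \xi) \big)_{0 \le k \le q} \Big).
\end{equation}
The second entry lies in $\cJ_n$. The last $q+1$ entries are regarded as polynomials in $v$, and their degrees are bounded independently of $n$. By \S\ref{ss:field}, all entries are polynomial in $(\bfm, \xi, \lambda, \lambda')$ and commute with linear substitutions. So \eqref{eqn:phi} is a family of natural maps parametrized by $T$.

The generic member of this family is a natural map over the algebraic closure $\overline{K}$. Apply Lemma~\ref{lem:uniform} to it, and fix an $N$ that works for every chart.

\begin{definition}
A pair $(\bfm, w) \in T \times \cJ_\infty$ is {\bf good} if, for some chart, $\phi_\bfm$ has an $N$-limit of the form $(1, w, \overline{a}_0, \dots, \overline{a}_q)$ with $\overline{a}_0 \ne 0$.
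\end{definition}

By Theorem~\ref{thm:gl}(b), the good pairs form a $\GL$-constructible set $Z$. Fix an $n_0$ for $Z$ as in Lemma~\ref{lem:restrict}. The next result says that one good jet is enough to place a polynomial in the closure.

\begin{proposition} \label{prop:sound}
Let $\bfm \in T \cap \bN^s$. Let $f$ and $\Delta$ be as in Proposition~\ref{prop:identity}. Suppose that $\Delta(0,v)$ is not identically zero and that $(\bfm, f^{\le \ell})$ is good. Then there are $n' \ge n$ and a Laurent polynomial $\xi(\eps)$ with coefficients in $\cP_{n'}$ such that:
\begin{enumerate}[\rm (a)]
\item the exponents of $\eps$ in $\xi(\eps)$ are bounded in terms of $\Gamma$ and $T$, and $\pi(\xi(\eps)) \ne 0$;
\item the polynomials $h_1, \dots, h_s$ attached to $(\bfm, \xi(\eps))$ converge;
\item $F_{\bfm, \xi(\eps)}$ converges to $f$.
\end{enumerate}
In particular, $f \in X_{\bfm,n}(\Gamma)$.
\end{proposition}

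\begin{proof}
Take a chart and an arc $(\xi(\eps), \lambda(\eps), \lambda'(\eps))$ which show that the pair is good. Choose $n' \ge n$ so that $\overline{a}_0$ remains nonzero when the variables after the first $n'$ are set to zero, and apply this retraction to the arc. The first entry of \eqref{eqn:phi} tends to $1$. This gives (a), and shows that $F_{\bfm,\xi(\eps)}^{\le \ell}$ converges to $f^{\le \ell}$.

Let $v \in \bC^{n'}$ satisfy $\overline{a}_0(v) \ne 0$. Then $a_0(\bfm, \rho_v \xi(\eps)) \ne 0$, and the value of $u_k = a_k/a_0$ at $(\bfm, \rho_v \xi(\eps))$ converges to $\overline{u}_k = \overline{a}_k(v) / \overline{a}_0(v)$. By \eqref{eqn:chart}, each $\partial^i F$ is the polynomial in $u$ obtained by applying the vector field $H$ to $u_1$ a total of $i$ times. So every coefficient of $F_{\bfm,\xi(\eps)}(tv)$ converges. The limit is $w_1(t)$, where $w$ is the formal solution of $w' = H_\bfm(w)$ with $w(0) = \overline{u}$. Also, $\partial^i p_j / p_j$ is a polynomial in $\partial p_j / p_j$ and its derivatives, and hence in $u$. So every coefficient of $h_j(tv)$ converges.

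A polynomial over $\bC(\!(\eps)\!)$ that converges on a Zariski dense set of lines through the origin converges, because the coefficient of each negative power of $\eps$ vanishes on those lines. By Lemma~\ref{lem:taylor}, this applies to the $h_j$ and to $F_{\bfm,\xi(\eps)}$. So (b) holds, and $F_{\bfm,\xi(\eps)}$ has a limit $f_0 \in X_{\bfm,n'}(\Gamma)$.

We have $f_0^{\le \ell} = f^{\le \ell}$, and $f_0(tv) = w_1(t)$ for $v$ as above. If also $\Delta(0,v) \ne 0$, then Proposition~\ref{prop:identity} gives $f_0(tv) = f(tv)$; here $f$ and $\Delta$ involve only the first $n$ coordinates of $v$. These $v$ are dense, so $f_0 = f$. This proves (c). Setting the extra variables to zero shows that $f \in X_{\bfm,n}(\Gamma)$.
\end{proof}

\section{Proof of the main results} \label{sec:proof}

We keep the notation of \S\S\ref{sec:circuits}--\ref{sec:limits}. Let $\cD = \bC[T][z_\nu \mid \nu \in \bN^{n_0}]$ be the ring of differential polynomials in one unknown function of $n_0$ variables. Let $I$ be the kernel of the map $\cD \to A_{n_0}$ that sends $z_\nu$ to $\partial^\nu F$. The polynomial $\sum_{|\nu| \le \ell} z_\nu x^\nu / \nu!$ defines a morphism $\Spec \cD \to T \times \cJ_{n_0}$. We regard $Z \cap (T \times \cJ_{n_0})$ as a constructible subset of the scheme $T \times \cJ_{n_0}$, and call a prime of $\cD$ {\bf good} if it maps into this subset.

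\begin{proposition} \label{prop:complete}
Every prime differential ideal $\fq$ of $\cD$ with $I \subseteq \fq$ and $\fq \cap \bC[T] = 0$ is good.
\end{proposition}

\begin{proof}
Write $L = L_{n_0}$, and let $R \subseteq L$ be the $K$-algebra generated by the $\partial^\nu F$. It is a localization of $\cD/I$, and $\fq$ induces a prime differential ideal of it. By Theorem~\ref{thm:extension}, this prime is the contraction of the maximal ideal of a monotone valuation ring $\cO \supseteq R$. Let $\kappa \supseteq K$ be the residue field of $\cO$.

For each nonzero $v \in \bC^{n_0}$, the ring $(\rho_v^*)^{-1}(\cO)$ is a monotone valuation ring of $L_1$. It contains $S$, so it contains a chart. There are finitely many charts, so one chart $u$ has $\rho_v^* u_1, \dots, \rho_v^* u_q \in \cO$ for a Zariski dense set of $v$.

Regard $\rho_v^* a_k$ as a polynomial in $v$ with coefficients in $L$. The value of a nonzero polynomial over $L$ at a general point of $\bC^{n_0}$ has the same valuation as a coefficient of least valuation, as one sees by dividing by that coefficient and reducing to $\kappa$. Let $\lambda$ be the inverse of a coefficient of least valuation of $\rho_v^* a_0$. Since $u_k = a_k/a_0$, evaluation at a general $v$ in our dense set shows that all coefficients of all the $\lambda \, \rho_v^* a_k$ lie in $\cO$.

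Let $\xi$ be the tautological $L$-point of $\cP_{n_0}$, and put $\lambda' = \pi^{-2\ell}$. The generic member of the family \eqref{eqn:phi} sends $(\xi, \lambda, \lambda')$ to a point with coordinates in $\cO$. The reduction of this point is a $\kappa$-point
\[
(1, w, \overline{a}_0, \dots, \overline{a}_q), \qquad \overline{a}_0 \ne 0,
\]
of the closure of the image of that map in $n_0$ variables. The $N$-limits in $n_0$ variables form a constructible set, which by the choice of $N$ contains all $\overline{K}$-points of this closure. It therefore contains the whole closure, and in particular our $\kappa$-point. So $(\mu, w)$ lies in $Z$. The point of $T \times \cJ_{n_0}$ underlying $(\mu, w)$ is the image of $\fq$.
\end{proof}

\begin{corollary} \label{cor:finite}
There are $P_1, \dots, P_t \in I$ and a nonzero $b \in \bC[T]$ such that every prime differential ideal of $\cD$ which contains $P_1, \dots, P_t$ and does not contain $b$ is good.
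\end{corollary}

\begin{proof}
The space $\Spec \cD$ is compact in the constructible topology. The differential primes that are not good form a closed subset for this topology. So do the primes that contain a given $P \in I$, and the primes that omit a given nonzero $b \in \bC[T]$. By Proposition~\ref{prop:complete}, the intersection of all these closed sets is empty, so a finite number of them have empty intersection. Multiply together the elements $b$ that occur.
\end{proof}

Shrink $T$ once more so that $b$ is invertible. We regard the polynomial $P_0$ of \eqref{eqn:ode} as an element of $I$, using derivatives in the first variable only.

\begin{proposition} \label{prop:stratum}
Let $\bfm \in T \cap \bN^s$ and $f \in \bC[x_1, \dots, x_n]$. The following are equivalent:
\begin{enumerate}[\rm (a)]
\item $f \in X_{\bfm,n}(\Gamma)$.
\item For every affine map $\psi \colon \bC^{n_0} \to \bC^n$, the polynomial $f \circ \psi$ satisfies the differential equations $P_{0,\bfm} = P_{1,\bfm} = \cdots = P_{t,\bfm} = 0$.
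\item After a general translation of the variables, $f$ satisfies the hypotheses of Proposition~\ref{prop:sound}.
\end{enumerate}
\end{proposition}

\begin{proof}
(a)$\Rightarrow$(b). Composition with $\psi$ sends outputs to outputs, so $f \circ \psi \in X_{\bfm,n_0}(\Gamma)$. Applying $\tau$ shows that each $F_{\bfm,\xi}$ in $n_0$ variables satisfies the equations. By Lemma~\ref{lem:taylor}, so does every element of $X_{\bfm,n_0}(\Gamma)$.

(b)$\Rightarrow$(c). Every line is the image of the first axis under some $\psi$, so Proposition~\ref{prop:identity} applies to $f$ and provides $\Delta$. For general $x$, the polynomial $\Delta(x,v)$ in $v$ is nonzero.

For $x \in \bC^n$, let $f_x$ be the translate $x' \mapsto f(x + x')$. Let $G$ be the set of pairs $(x, M)$, with $M \colon \bC^{n_0} \to \bC^n$ linear, such that $(\bfm, f_x^{\le \ell} \circ M)$ is good. This is a constructible set. Take any pair $(x,M)$. Evaluating at $\bfm$ and sending $z_\nu$ to $\partial^\nu(f_x \circ M)$ defines a differential homomorphism from $\cD$ to the polynomial ring in $n_0$ variables. By (b) and Corollary~\ref{cor:finite}, its kernel is a good prime. This means that the $\ell$-jet of $f_x \circ M$ at a general point $x' \in \bC^{n_0}$ is good, that is, $(x + Mx', M) \in G$. So $(x,M)$ lies in the closure of $G$.

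Thus $G$ is dense, and it contains a dense open set. For general $x$, it follows that $(\bfm, f_x^{\le \ell} \circ M)$ is good for general $M$. By the choice of $n_0$, the pair $(\bfm, f_x^{\le \ell})$ is good.

(c)$\Rightarrow$(a). This is Proposition~\ref{prop:sound}, since $X_{\bfm,n}(\Gamma)$ is stable under translations.
\end{proof}

The construction applies to a dense open subset of any irreducible closed subvariety of $\bC^s$. By noetherian induction, $\bC^s$ is a finite union of varieties $T$ for which Proposition~\ref{prop:stratum} holds. Taking the maximum of the constants that occur proves the following.

\begin{theorem} \label{thm:pde}
For every circuit $\Gamma$ there is a constant $C$ with the following property. For each $\bfm \in \bN^s$, there is a system of at most $C$ polynomial differential equations with constant coefficients, of order and degree $\le C$, for one function of $n_0 \le C$ variables, such that for all $n$ and all $f \in \bC[x_1, \dots, x_n]$,
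\[
f \in X_{\bfm,n}(\Gamma) \iff \text{$f \circ \psi$ solves the system for every affine map $\psi \colon \bC^{n_0} \to \bC^n$.}
\]
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:powers}]
For fixed $\psi$, the coefficients of the derivatives of $f \circ \psi$ are linear in the coefficients of $f$. So the conditions in Theorem~\ref{thm:pde} are equations of degree $\le C$, which proves Theorem~\ref{thm:main}. For Theorem~\ref{thm:powers}, set one variable equal to $1$, which is a linear identification of forms with polynomials of bounded degree. Then take $s = r$, $e_i = e$, $p_j = g_j$ for $j \le r$, and $p_{r+1} = y_1 + \cdots + y_r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
In this proof, ``bounded'' means bounded in terms of $\Gamma$. Let $f \in X_{\bfm,n}(\Gamma)$. The vector $\bfm$ lies in one of the finitely many varieties $T$ above. Translating the variables, or setting some of them to zero, does not increase the cost of a computation. So by Proposition~\ref{prop:stratum} we may assume that we have an arc $\xi(\eps) = (g(\eps), y(\eps))$ as in Proposition~\ref{prop:sound}. Put $h_{s+1} = F_{\bfm,\xi(\eps)}$. Then $h_1, \dots, h_{s+1}$ converge, $h_{s+1} \equiv f \pmod \eps$, and by Lemma~\ref{lem:taylor},
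\begin{align*}
h_j &= p_j(\xi)^{-1} \, p_j(g, \ y_1 h_1^{m_1}, \dots, y_{j-1} h_{j-1}^{m_{j-1}}) \qquad (j \le s), \\
h_{s+1} &= p_{s+1}(g, \ y_1 h_1^{m_1}, \dots, y_s h_s^{m_s}).
\end{align*}
Each $p_j(\xi)$ with $j \le s$ is a nonzero Laurent polynomial with bounded exponents, so its inverse has a pole of bounded order. Hence there is a bounded $B$ such that each $\eps^B h_j$ is a polynomial of bounded degree, with coefficients in $\bC[\![\eps]\!]$, in the convergent elements $\eps^N g_i$ and $h_1^{m_1}, \dots, h_{j-1}^{m_{j-1}}$.

Put $k_j = 1 + (s+1-j)B$. For $j = 1, \dots, s+1$ in turn, we compute the coefficients of $1, \eps, \dots, \eps^{k_j - 1}$ in $h_j$. The coefficients of the $g_i$ are permitted inputs. Given the $h_i^{m_i}$ modulo $\eps^{k_i}$ for $i < j$, we get $h_j$ modulo $\eps^{k_j}$ by a bounded number of additions and multiplications, because $k_i \ge k_j + B$. To pass from $h_j$ to its power, let $\overline{h}_j$ be its limit and put $k = \min(k_j, m_j)$. Then
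\[
h_j^{m_j} \equiv \overline{h}_j^{\, m_j - k} \sum_{i=0}^{k} \binom{m_j}{i} \, \overline{h}_j^{\, k-i} \, (h_j - \overline{h}_j)^i \pmod{\eps^{k_j}}.
\]
This takes one power and a bounded number of other operations. The last step produces $f$.
\end{proof}

\section{Several outputs} \label{sec:outputs}

A circuit with $d$ outputs is defined as before, with $p_{s+1}$ replaced by a $d$-tuple of polynomials. Then $X_{\bfm,n}(\Gamma)$ is a variety of $d$-tuples of polynomials.

\begin{theorem} \label{thm:outputs}
Theorems~\ref{thm:main}, \ref{thm:exact} and \ref{thm:pde} hold for circuits with $d$ outputs, where the differential equations now have $d$ unknown functions.
\end{theorem}

\begin{proof}
The fields $L_n$ do not depend on the outputs, and $F$ becomes a tuple $(F_1, \dots, F_d)$ of elements of $A_n$. In \S\ref{ss:charts}, put all of the $F_i$ in $S$, list them first in every chart, and choose an equation \eqref{eqn:ode} for each. Proposition~\ref{prop:identity} applies to each component; take the largest $\ell$ and the product of the polynomials $\Delta$. Replace $\cJ_n$ by $\cJ_n^{\oplus d}$, and let $\cD$ be the ring of differential polynomials in $d$ unknowns. With these changes, the proofs in \S\ref{ss:good} and \S\ref{sec:proof} apply as written.
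\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:networks}]
The outputs of the network are forms of degree $m_1 \cdots m_L$, so we may set one input variable equal to $1$. The rows of $W_1$ then become $d_1$ arbitrary polynomials of degree $\le 1$. Take these as inputs of a circuit, together with the entries of $W_2, \dots, W_{L+1}$ as inputs of degree $0$, and use one gate $y_j$ for each hidden neuron. The scalar $c_j$ can be absorbed into the corresponding column of the next matrix, so the circuit and the network have the same outputs. The circuit depends only on $d_1, \dots, d_{L+1}$, and Theorem~\ref{thm:outputs} applies.
\end{proof}

\end{document}
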